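\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,url}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Prob}{Prob}

\title{Two-dimensional CAT(0) complexes have property A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\parskip\bigskipamount

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Corollary}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}
\maketitle

\begin{abstract}
We prove that every two-dimensional piecewise Euclidean CAT(0) complex with finitely many shapes of cells has Yu's property A. The complex need not be locally finite. We deduce that a group acting on such a complex with exact vertex stabilizers is exact. In particular, all groups acting geometrically on two-dimensional piecewise Euclidean CAT(0) complexes are exact, as are all two-dimensional Artin groups, and no box space of a non-amenable group coarsely embeds into such a complex.
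\end{abstract}

\section*{Introduction}

Yu \cite{Yu} introduced property A as a criterion for a metric space to embed coarsely into Hilbert space. We use the following form of it. It makes sense without any local finiteness, and agrees with Yu's definition for discrete spaces with bounded geometry \cite{HR}. We write $\Prob(X)$ for the set of non-negative unit vectors in $\ell^1(X)$.

\begin{definition}
A metric space $(X,d)$ has \emph{property A} if for all $R,\varepsilon>0$ there are $S>0$ and a map $\phi:X\longrightarrow \Prob(X)$ such that
\begin{description}
\item[$(1)$] $\|\phi(x)-\phi(x')\|_1\leq\varepsilon$ whenever $d(x,x')\leq R$;
\item[$(2)$] $\Supp\phi(x)$ lies in the closed ball $B_S(x)$ for every $x$.
\end{description}
\end{definition}

A countable group has property A if and only if it acts amenably on a compact space, if and only if its reduced $C^*$-algebra is exact \cite{HR,Oz1}. Such groups are called \emph{exact}.

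The basic examples of spaces without property A are \emph{box spaces}. These are the coarse disjoint unions of the Cayley graphs of $G/N_i$, where $G$ is finitely generated and $\{N_i\}$ is a nested sequence of finite index normal subgroups with trivial intersection. A box space has property A exactly when $G$ is amenable \cite{Roe}. Some box spaces of free groups nevertheless embed into Hilbert space.

\begin{thm}[\cite{AGS} for $m=2$, \cite{Khu} for $m\geq 3$]
The box space of a finitely generated free group defined by $N_{i+1}=[N_i,N_i]N_i^m$, starting from the whole group, coarsely embeds into Hilbert space.
\end{thm}

This phenomenon is compatible with non-positive curvature. Using homology covers of the same kind, Osajda constructed non-exact groups which act properly on infinite-dimensional CAT(0) cube complexes \cite{Osa}. It is a long-standing question whether finite-dimensional CAT(0) geometry rules it out, and in particular whether every group acting geometrically on a CAT(0) space is exact.

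The answer is known to be positive in several classes with additional combinatorial structure.

\begin{thm}[\cite{BCGNW}, \cite{Cam}]
Finite-dimensional CAT(0) cube complexes and affine buildings have property A.
\end{thm}

Wright showed that such cube complexes even have finite asymptotic dimension \cite{Wri}, and L\'ecureux treated general buildings \cite{Lec}. Recently, Blufstein, Chepoi, Gui and Osajda proved property A for uniformly locally finite \emph{fit} systolic complexes, in which the size of the intervals is restricted \cite{BCGO}. These arguments rely on walls, apartments or control of intervals, and a general CAT(0) complex offers none of these. To our knowledge, even coarse embeddability into Hilbert space has remained open for two-dimensional complexes with a geometric group action. We settle the two-dimensional polyhedral case.

\begin{definition}
A piecewise Euclidean complex has \emph{finitely many shapes} if its cells fall into finitely many isometry classes.
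\end{definition}

This holds whenever a group acts by cellular isometries with finitely many orbits of cells. Our main result is the following.

\begin{thm}
Every piecewise Euclidean CAT(0) complex of dimension at most $2$ with finitely many shapes has property A.
\end{thm}

The hypothesis on shapes cannot be dropped, as we recall at the end of the paper. No local finiteness is assumed, which allows us to treat actions that are far from proper.

\begin{thm}
Let a countable group $G$ act by cellular isometries on a countable piecewise Euclidean CAT(0) complex of dimension at most $2$ with finitely many shapes. If the vertex stabilizers are exact, then $G$ is exact.
\end{thm}

The analogous statement for cube complexes is due to Guentner and Niblo \cite{GN}. Our theorem applies to the fundamental group of every finite non-positively curved piecewise Euclidean $2$-complex. It also shows that all two-dimensional Artin groups are exact. Exactness was known for Artin groups of type FC \cite{GN}, for two-dimensional Artin groups of hyperbolic type \cite{HH}, and for those of large type \cite{BCGO}.

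We do not prove that these complexes have finite asymptotic dimension, and our argument does not cover higher dimensions.

\section*{Outline}

For each $k$ we construct a map $\Psi$ from the complex $X$ to its vertex set which moves points a bounded distance and takes $O(k)$ values on each ball of radius $k$. Property A then follows by an averaging argument of Ozawa \cite{Oz2}. A similar counting criterion, due to \v{S}pakula and Wright \cite{SW}, is the starting point of \cite{BCGO}.

Fix a base point $o$ and push the ball far along the geodesics towards $o$. These geodesics become almost parallel, so they lie close to a product $Y\times\mathbb{R}$, and in dimension two $Y$ is a tree. If the relevant part of $Y$ is a segment, the ball has been compressed to linear size. The difficulty is that $Y$ may branch, so that the image of the ball is still exponentially large.

A line along which $Y\times\mathbb{R}$ branches must run in the $1$-skeleton. We call a long geodesic in the $1$-skeleton a \emph{rail}. As there are finitely many shapes, nearby rails are parallel \emph{exactly}, and not merely in the limit. They therefore span a genuine product of a tree and an interval inside $X$. In this product, the sphere about $o$ is the graph of a function on the tree. This function is almost constant, and it disappears in any limit, but it is strictly concave. It therefore orients the tree towards a single point. Moving sideways according to this orientation compresses the ball onto a segment.

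The idea of following one flow by a second one in a transverse space goes back to work on the boundaries of buildings and CAT(0) spaces, see \cite{CL,Lec}. The new point is that the second direction can be read off from the curvature of the sphere, however slight it is.

\section*{Limits of complexes}

From now on, $X$ is a piecewise Euclidean CAT(0) complex of dimension at most $2$ with finitely many shapes. After two barycentric subdivisions we may assume that $X$ is simplicial. Subdividing preserves the hypotheses of both theorems, since the stabilizer of a cell has a finite index subgroup fixing one of its vertices. Let $V$ be the vertex set. We will use the following results of Bridson, see \cite[I.7.16, I.7.19, I.7.28, I.7.29]{BH}.

\begin{enumerate}[(a)]
\item $X$ is complete. There is a constant $C\geq 1$ such that every geodesic segment of length $\ell$ is a concatenation of at most $C(\ell+1)$ segments each lying in a simplex, and is contained in a subcomplex with at most $C(\ell+1)$ vertices.
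\item Each point has a neighbourhood isometric to a ball about the apex of the Euclidean cone over its link. The link is a metric graph whose edge lengths are bounded away from zero. For a point of an open triangle, it is a circle.
\end{enumerate}

We first fix a way of rounding points to vertices. For $p\in X$, choose a vertex $[p]$ at which the barycentric coordinate of $p$ is at least $1/3$.

\begin{Lemma}\label{Round}
There is $\delta\in(0,1/10)$ with the following property. If $A\subset X$ lies within distance $2\delta$ of a geodesic segment of length $\ell$, then $[p]$ takes at most $C(\ell+1)$ values as $p$ ranges over $A$.
\end{Lemma}

\begin{proof}
The barycentric coordinates are affine on simplices and there are finitely many shapes, so they are Lipschitz on $X$ with a common constant. Hence for small $\delta$, if $d(p,q)\leq2\delta$, then the coordinate of $q$ at $[p]$ is positive. Thus $[p]$ belongs to every subcomplex containing $q$. Now apply (a).
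\end{proof}

We fix this $\delta$, and a non-principal ultrafilter $\omega$ on $\mathbb{N}$. Limits are taken along $\omega$, and ``almost all $n$'' refers to $\omega$. Given points $x_n\in X$, the ultralimit $X_\omega=\lim(X,x_n)$ is a complete CAT(0) space \cite[II.3.10]{BH}. The next lemma says that its finite subcomplexes occur in $X$ without any error. This is where the hypothesis on shapes is essential.

\begin{Lemma}\label{Transfer}
The space $X_\omega$ is a simplicial complex with finitely many shapes. Its simplices are the limits of sequences of simplices $\sigma_n$ of $X$ at bounded distance from $x_n$.

If $L$ is a finite subcomplex of $X_\omega$, then for almost all $n$ there is a simplicial map $\iota_n:L\longrightarrow X$ which sends each simplex $\lim\sigma_n$ of $L$ to $\sigma_n$ and satisfies
$$d_X(\iota_n(p),\iota_n(q))=d_{X_\omega}(p,q)\qquad\text{and}\qquad \lim\iota_n(p)=p$$
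for all $p,q\in L$.
\end{Lemma}

\begin{proof}
Define a complex $\mathcal{X}$ as follows. Its vertices are the sequences of vertices of $X$ at bounded distance from $x_n$, up to equality for almost all $n$. A set of vertices spans a simplex if its representatives span a simplex $\sigma_n$ for almost all $n$. The edge lengths of $\sigma_n$ are the same for almost all $n$, and we give them to the simplex of $\mathcal{X}$. A point $p$ of this simplex determines points $p_n\in\sigma_n$ with the same barycentric coordinates. The map $p\mapsto\lim p_n$ from $\mathcal{X}$ to $X_\omega$ is onto, as we see by taking limits of barycentric coordinates.

Let $\sigma,\sigma'$ be simplices of $\mathcal{X}$. We claim that for almost all $n$,
\begin{equation}\label{exact}
d_X(p_n,p'_n)=d_{\mathcal{X}}(p,p')\qquad\text{for all }p\in\sigma,\ p'\in\sigma'.
\end{equation}
Call a finite sequence of simplices a \emph{gallery} if consecutive simplices intersect. Order the vertices of each simplex. The \emph{type} of the gallery records the edge lengths of its simplices and the coincidences among their vertices. Orderings of the vertices of $\sigma$ and $\sigma'$ are fixed once and for all, and induce orderings for $\sigma_n$ and $\sigma_n'$.

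By (a), there is $m$ independent of $n$ such that any geodesic from $\sigma_n$ to $\sigma'_n$ runs through a gallery from $\sigma_n$ to $\sigma'_n$ with at most $m$ simplices. Such galleries have finitely many possible types. So the set of types which occur is the same for almost all $n$. The distance between points of $\sigma_n$ and $\sigma'_n$, as a function of their barycentric coordinates, is determined by this set. It is therefore the same function for almost all $n$.

Each of these types also occurs between $\sigma$ and $\sigma'$, which gives the inequality $\geq$ in \eqref{exact}. Conversely, any piecewise linear path from $p$ to $p'$ in $\mathcal{X}$ has a copy of the same length from $p_n$ to $p'_n$ for almost all $n$, which gives the inequality $\leq$.

It follows that $\mathcal{X}\longrightarrow X_\omega$ is an isometry. For a finite subcomplex $L$, put $\iota_n(p)=p_n$ and apply \eqref{exact} to the finitely many pairs of simplices of $L$.
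\end{proof}

If $c$ is a geodesic line in $X_\omega$, the union of the lines parallel to $c$ is convex. It splits isometrically as $Y\times\mathbb{R}$, where $Y$ is CAT(0) and $c(t)=(y_0,t)$ \cite[II.2.14]{BH}. The next lemma is where we use the dimension. By a \emph{finite tree} we mean the convex hull of finitely many points in an $\mathbb{R}$-tree.

\begin{Lemma}\label{Tree}
The space $Y$ is an $\mathbb{R}$-tree. If $y$ is a branch point of $Y$, then $\{y\}\times\mathbb{R}$ lies in the $1$-skeleton of $X_\omega$. If $Y_0\subset Y$ is a finite tree and $I$ is a compact interval, then $Y_0\times I$ lies in a finite subcomplex of $X_\omega$.
\end{Lemma}

\begin{proof}
Take two segments in $Y$ issuing from a point $y$ at an angle $\alpha$, and let $p=(y,t)$. Their products with $\mathbb{R}$ are flat strips. These give two geodesic paths $u,u'$ of length $\pi$ in the link of $p$, both starting at the downward direction of $\{y\}\times\mathbb{R}$. In the product we have
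$$\cos\angle(u(s),u'(s))=\cos^2s+\sin^2s\cos\alpha.$$
The link is a graph, so for small $s$ this angle is either $0$ or $2s$. Hence $\alpha$ is $0$ or $\pi$.

Now take $a,b,e\in Y$, and let $m$ be the point of $[a,b]$ nearest to $e$. The angles at $m$ between $[m,e]$ and each of $[m,a]$ and $[m,b]$ are at least $\pi/2$ whenever they are defined, so they equal $\pi$. Thus the triangle $abe$ is a tripod, and $Y$ is an $\mathbb{R}$-tree.

If $y$ is a branch point, we obtain three paths in the link of $(y,t)$ leaving the downward direction in three different ways. The link is then not a circle, so $(y,t)$ is not in an open triangle.

Finally, $Y_0\times I$ is a finite union of flat rectangles, possibly degenerate. Near any of its points, such a rectangle is the cone over at most two points, an arc, or a circle in the link, of length at most $2\pi$. By (b), it locally lies in finitely many simplices. Compactness completes the proof.
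\end{proof}

\section*{Rails}

Fix a vertex $o\in V$ and write $f(x)=d(o,x)$. The function $f$ is $1$-Lipschitz. Its sublevel sets $B_r(o)$ are strictly convex: we have $f<r$ at the interior points of a geodesic joining two distinct points of $B_r(o)$.

\begin{definition}
A \emph{radial segment} of \emph{level} $r$ and \emph{size} $T$ is a geodesic $\gamma:[-T,T]\longrightarrow X$ with $f(\gamma(t))=r+t$ for all $t$. A \emph{rail} of level $r$ and size $T$ is a geodesic $\rho:[-T,T]\longrightarrow X$ with image in the $1$-skeleton and with $f(\rho(0))=r$.

Two such paths $\alpha,\beta$ are \emph{$K$-close} if they have the same level and $d(\alpha(t),\beta(t))\leq K$ for every $t$ at which both are defined.
\end{definition}

Both propositions of this section are proved by passing to the following limit. Let $\gamma_n$ be radial segments of levels $r_n$ whose sizes tend to infinity, and let $X_\omega=\lim(X,\gamma_n(0))$. The $\gamma_n$ converge to a line $c(t)=(y_0,t)$, whose parallel set we write as $Y\times\mathbb{R}$. The functions $f-r_n$ converge to a $1$-Lipschitz function $b$ on $X_\omega$ with $b(c(s))=s$. So
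$$|b(y,t)-s|\leq\sqrt{d(y,y_0)^2+(t-s)^2}$$
for all $s$. Letting $s\rightarrow\pm\infty$, we find
\begin{equation}\label{height}
b(y,t)=t\qquad\text{on }Y\times\mathbb{R}.
\end{equation}
Now take any sequence of rails or radial segments which are $K$-close to the $\gamma_n$ and whose sizes tend to infinity. Its limit is a line parallel to $c$, and $b$ vanishes at its point of parameter $0$. By \eqref{height}, this line has the form $t\mapsto(y,t)$ with $d(y,y_0)\leq K$.

We first show that a family of radial segments can only branch in the presence of a rail.

\begin{Prop}\label{Branch}
For all $N,K,T_1$ there is $T\geq T_1$ with the following property. Let $\gamma^1,\dots,\gamma^N$ be pairwise $K$-close radial segments of size at least $T$. Then at least one of the following holds:
\begin{description}
\item[$(1)$] the points $\gamma^i(0)$ lie within $\delta$ of a geodesic segment of length at most $K$;
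\item[$(2)$] some rail of size $T_1$ is $(K+1)$-close to every $\gamma^i$.
\end{description}
\end{Prop}

\begin{proof}
Suppose not. Take counterexamples $\gamma^1_n,\dots,\gamma^N_n$ of levels $r_n$ whose sizes tend to infinity, and pass to the limit based at $\gamma^1_n(0)$. We obtain lines $t\mapsto(y_i,t)$. The convex hull $Y_0$ of the $y_i$ is a finite tree of diameter at most $K$.

Suppose that $Y_0$ is a segment $[y_i,y_j]$. The geodesics $[\gamma^i_n(0),\gamma^j_n(0)]$ converge to $Y_0\times\{0\}$, which contains all the points $(y_l,0)$. So (1) holds for almost all $n$.

Otherwise $Y_0$ has a branch point $y$. By Lemma \ref{Tree}, the segment $\{y\}\times[-T_1-1,T_1+1]$ lies in the $1$-skeleton of a finite subcomplex. By Lemma \ref{Transfer}, $\rho_n(t)=\iota_n(y,t)$ is then a geodesic in the $1$-skeleton of $X$ for almost all $n$.

By \eqref{height}, $f(\rho_n(t))-r_n$ tends to $t$. So there are $t_n\rightarrow0$ with $f(\rho_n(t_n))=r_n$, and the path $t\mapsto\rho_n(t+t_n)$, $|t|\leq T_1$, is a rail of level $r_n$. Its distance from $\gamma^i_n(t)$ tends to $d(y,y_i)\leq K$, uniformly in $t$ since all the paths are $1$-Lipschitz. So (2) holds for almost all $n$. In both cases we have a contradiction.
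\end{proof}

Next we show that long rails near a radial segment lie in an exact product.

\begin{Prop}\label{Product}
For all $N,K$ there is $T_1\geq3$ with the following property. Let $\gamma$ be a radial segment of level $r$ and size at least $T_1$. Let $\rho^1,\dots,\rho^N$ be rails of size $T_1$, each $K$-close to $\gamma$. Then there are a finite tree $Y_0$ of diameter at most $2K$, points $y_i\in Y_0$, numbers $c_i\in[-\delta,\delta]$, and an isometric embedding
$$j:Y_0\times[-2,2]\longrightarrow X$$
such that
\begin{description}
\item[$(1)$] $\rho^i(t)=j(y_i,t+c_i)$ for all $i$ and all $|t|\leq1$;
\item[$(2)$] $|f(j(y,t))-r-t|\leq\delta$ for all $(y,t)\in Y_0\times[-2,2]$.
\end{description}
\end{Prop}

\begin{proof}
Suppose not. Take counterexamples $\gamma_n,\rho^1_n,\dots,\rho^N_n$ of levels $r_n$ with $T_1\rightarrow\infty$, and pass to the limit. The rails converge to lines $t\mapsto(y_i,t)$. Let $Y_0$ be the convex hull of the $y_i$. Its diameter is at most $2K$.

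The restriction of $\rho^i_n$ to $[-3,3]$ runs along a path $e^i_n$ made of a bounded number of edges. The limits of these edges form an edge path $e^i$ in $X_\omega$, along which $\{y_i\}\times[-3,3]$ runs. By Lemma \ref{Tree}, some finite subcomplex $L$ contains $Y_0\times[-2,2]$ and all the $e^i$. Let $j_n$ be the restriction of $\iota_n:L\longrightarrow X$ to $Y_0\times[-2,2]$. By Lemma \ref{Transfer}, this is an isometric embedding for almost all $n$.

The map $\iota_n$ carries $e^i$ onto $e^i_n$ and preserves arc length. Hence $\rho^i_n(t)=j_n(y_i,t+c_{i,n})$ for $|t|\leq1$, with shifts $c_{i,n}$ tending to $0$. Moreover, $f(j_n(y,t))-r_n$ tends to $t$ by \eqref{height}. The convergence is uniform, since these are $1$-Lipschitz functions on a compact space. So $j_n$ satisfies (1) and (2) for almost all $n$, a contradiction.
\end{proof}

We now work inside $X$ itself, in the situation of Proposition \ref{Product}. Define
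$$h(y)=\max\{t\in[-2,2]: f(j(y,t))\leq r\}\qquad(y\in Y_0).$$
By (2), $h$ is well defined and $|h|\leq\delta$.

\begin{Lemma}\label{Concave}
The function $h$ attains its maximum at a unique point $z\in Y_0$. For $a,a'\in Y_0$, its maximum on $[a,a']$ is attained only at the point $m(a,a')$ of $[a,a']$ nearest to $z$. This point lies in $[a,z]\cap[a',z]$.
\end{Lemma}

\begin{proof}
Let $y\neq y'$. The points $j(y,h(y))$ and $j(y',h(y'))$ lie in $B_r(o)$, and the geodesic joining them is the image of a straight segment in $[y,y']\times[-\delta,\delta]$. At interior points of this geodesic we have $f<r$, so the second coordinate can be increased slightly without leaving $B_r(o)$. Hence $h$ is strictly concave along every geodesic of $Y_0$.

Since $j^{-1}(B_r(o))$ is compact, $h$ attains a maximum. By strict concavity, it does so at a single point $z$, and $h$ increases strictly along every geodesic ending at $z$. In a tree, the geodesic from any point of $[a,a']$ to $z$ passes through $m(a,a')$. The lemma follows.
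\end{proof}

We will need to describe these maxima without reference to $j$, which depends on the whole family of rails.

\begin{definition}
Let $\rho,\rho'$ be two rails, possibly equal, from a family as in Proposition \ref{Product}. For $|t|\leq1/2$, let $I_t$ be the geodesic from $\rho(t)$ to the nearest point of $\rho'$. Take the largest such $t$ for which $I_t$ meets $B_r(o)$. The \emph{crest} $M(\rho,\rho')$ is the unique point of $I_t\cap B_r(o)$.
\end{definition}

To see that this makes sense, write $\rho(t)=j(y,t+c)$ and $\rho'(t)=j(y',t+c')$ for $|t|\leq1$. Let $|t|\leq1/2$. The point of $\rho'([-1,1])$ nearest to $\rho(t)$ is $j(y',t+c)$. It is an interior point of this segment, so by convexity of the distance it is the nearest point on all of $\rho'$. Thus $I_t=j([y,y']\times\{t+c\})$.

The largest admissible $t$ therefore satisfies $t+c=\max_{[y,y']}h$, as $|h-c|\leq2\delta<1/2$. Lemma \ref{Concave} now shows that the crest is well defined, and that with $m=m(y,y')$,
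\begin{equation}\label{crest}
M(\rho,\rho')=j(m,h(m))\qquad\text{and}\qquad d(M(\rho,\rho'),\rho)=d(m,y).
\end{equation}
The definition of the crest involves only $\rho$, $\rho'$ and $o$. So \eqref{crest} holds for every embedding $j$ provided by Proposition \ref{Product} for a family containing $\rho$ and $\rho'$.

\section*{Property A}

We can now construct the maps described in the outline.

\begin{Thm}\label{Main}
For every $k\geq1$ there is a map $\Psi:X\longrightarrow V$ such that
$$\sup_{x\in X}d(x,\Psi(x))<\infty\qquad\text{and}\qquad|\Psi(B_k(x))|\leq60Ck\quad\text{for all }x\in X.$$
\end{Thm}

Fix $k$, and choose constants in the following order.
\begin{itemize}
\item $N$ is the least integer greater than $C(12k+3)$.
\item $T_1$ is given by Proposition \ref{Product} for $2N$ rails and $K=6k+1$. By repeating rails, it also works for smaller families.
\item $T>2k$ is given by Proposition \ref{Branch} for $N$, $K=2k$ and $T_1$.
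\end{itemize}
In the rest of this section, rails have size $T_1$ and radial segments have size $T$.

We assign a point $\Phi(\gamma)\in X$ to each radial segment $\gamma$. If no rail is $(2k+1)$-close to $\gamma$, we call $\gamma$ \emph{free} and put $\Phi(\gamma)=\gamma(0)$.

Otherwise, choose a rail $\rho_\gamma$ which is $(2k+1)$-close to $\gamma$. Call any rail which is $(4k+1)$-close to $\gamma$ a \emph{candidate} for $\gamma$. For each candidate $\rho$ the crest $M(\rho_\gamma,\rho)$ is defined, and its distance from $\rho_\gamma$ is at most $12k+2$ by \eqref{crest}. Choose a candidate $\rho'_\gamma$ for which this distance is within $\delta$ of its supremum over all candidates, and put
$$\Phi(\gamma)=M(\rho_\gamma,\rho'_\gamma).$$
In both cases, $d(\gamma(0),\Phi(\gamma))\leq14k+4$.

\begin{Prop}\label{Count}
On any set of pairwise $2k$-close radial segments, the map $\gamma\mapsto[\Phi(\gamma)]$ takes at most $2(N-1)$ values.
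\end{Prop}

\begin{proof}
We show that there are fewer than $N$ values on the free segments, and fewer than $N$ on the others.

Suppose that $\gamma^1,\dots,\gamma^N$ are free and give distinct values. Alternative (2) of Proposition \ref{Branch} is excluded, so the points $\Phi(\gamma^i)=\gamma^i(0)$ lie within $\delta$ of a geodesic of length at most $2k$. By Lemma \ref{Round}, they give at most $C(2k+1)<N$ values. This is a contradiction.

Suppose now that $\gamma^1,\dots,\gamma^N$ are not free and give distinct values. Write $\rho_i=\rho_{\gamma^i}$ and $\rho_i'=\rho'_{\gamma^i}$. These $2N$ rails are all $(6k+1)$-close to $\gamma^1$. Proposition \ref{Product} provides a single embedding $j:Y_0\times[-2,2]\longrightarrow X$ for all of them. Let $y_i,y_i'\in Y_0$ be the corresponding points, and let $z$ be the point where $h$ is maximal. Put
$$m_i=m(y_i,y_i')\qquad\text{and}\qquad b_i=m(y_i,y_1).$$
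By Lemma \ref{Concave}, both $m_i$ and $b_i$ lie on $[y_i,z]$, and $b_i$ also lies on $[y_1,z]$.

The rail $\rho_1$ is $(4k+1)$-close to $\gamma^i$, so it is a candidate for $\gamma^i$. The choice of $\rho_i'$ and \eqref{crest} give
$$d(y_i,m_i)\geq d(y_i,b_i)-\delta.$$
Hence $m_i$ lies within $\delta$ of $[b_i,z]$, which is contained in $[y_1,z]$.

As $|h|\leq\delta$, all the points $\Phi(\gamma^i)=j(m_i,h(m_i))$ lie within $2\delta$ of the geodesic $j([y_1,z]\times\{0\})$. Its length is at most $12k+2$. By Lemma \ref{Round}, these points give at most $C(12k+3)<N$ values, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
If $f(x)<2T$, put $\Psi(x)=o$. Otherwise let
$$r(x)=T\left(\lfloor f(x)/T\rfloor-1\right),$$
so that $r(x)\geq T$ and $r(x)+T\leq f(x)<r(x)+2T$. Let $\gamma_x$ be the radial segment of level $r(x)$ contained in $[o,x]$, and put $\Psi(x)=[\Phi(\gamma_x)]$. Then $d(x,\Psi(x))$ is bounded independently of $x$.

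Since $T>2k$, the integer $\lfloor f/T\rfloor$ takes at most two values on a ball of radius $k$. Let $x,x'$ be points of such a ball with $r(x)=r(x')=r$. The points $\gamma_x(t)$ and $\gamma_{x'}(t)$ are the nearest point projections of $x$ and $x'$ to the convex set $B_{r+t}(o)$. This projection is $1$-Lipschitz \cite[II.2.4]{BH}, so $\gamma_x$ and $\gamma_{x'}$ are $2k$-close. By Proposition \ref{Count}, the number of values of $\Psi$ on the ball is at most
$$4(N-1)\leq4C(12k+3)\leq60Ck.\qedhere$$
\end{proof}

The main theorem follows as in \cite{Oz2}. We give the argument, as it is short.

\begin{Corollary}\label{PropA}
The complex $X$ has property A. Moreover, the map $\phi$ in the definition can be chosen with values in $\Prob(V)$.
\end{Corollary}

\begin{proof}
Let $R\geq1$ and $n\in\mathbb{N}$, and let $\Psi$ be given by Theorem \ref{Main} for $k=(n+1)R$. For $0\leq i\leq n+1$ put $A_i(x)=\Psi(B_{iR}(x))$. These are non-empty finite sets. Write $u_A$ for the uniform probability vector on a finite set $A$, and define
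$$\phi(x)=\frac1n\sum_{i=1}^n u_{A_i(x)}.$$
The support of $\phi(x)$ lies within a bounded distance of $x$.

Suppose that $d(x,x')\leq R$. Both $A_i(x)$ and $A_i(x')$ contain $A_{i-1}(x)$ and are contained in $A_{i+1}(x)$. Hence
$$\|u_{A_i(x)}-u_{A_i(x')}\|_1\leq2\left(1-\frac{|A_{i-1}(x)|}{|A_{i+1}(x)|}\right)\leq2\log\frac{|A_{i+1}(x)|}{|A_{i-1}(x)|}.$$
Summing over $i$, we obtain
$$\|\phi(x)-\phi(x')\|_1\leq\frac4n\log\big(60C(n+1)R\big),$$
which tends to $0$ as $n\rightarrow\infty$.
\end{proof}

\section*{Groups and box spaces}

For a metrically proper action on $X$, exactness follows at once from Corollary \ref{PropA}. For general actions we use the following criterion of Ozawa, as is done in \cite{GN,HH}.

\begin{thm}[\cite{BO}, Proposition 5.2.1]
Let a countable group $G$ act on a compact space $Z$ and on a countable set $V$. Suppose that for every finite $E\subset G$ and every $\varepsilon>0$ there is a Borel map $\zeta:Z\longrightarrow\Prob(V)$ with
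$$\|s\zeta(\xi)-\zeta(s\xi)\|_1<\varepsilon\qquad\text{for all }s\in E,\ \xi\in Z.$$
Let $Z'$ be a compact $G$-space on which the stabilizer of each element of $V$ acts amenably. Then $G$ acts amenably on $Z\times Z'$.
\end{thm}

Every exact subgroup of $G$ acts amenably on the Stone--\v{C}ech compactification $\beta G$. So if the stabilizers are exact we may take $Z'=\beta G$, and conclude that $G$ is exact.

\begin{Thm}\label{Groups}
Suppose that $X$ is countable, and that a countable group $G$ acts on $X$ by simplicial isometries with exact vertex stabilizers. Then $G$ is exact.
\end{Thm}

\begin{proof}
We verify the criterion with $Z=\beta G$. Given $E$ and $\varepsilon$, choose $R\geq1$ with $d(o,so)\leq R$ for all $s\in E$. Let $\phi:X\longrightarrow\Prob(V)$ and $S$ be given by Corollary \ref{PropA} for $R$ and $\varepsilon/2$. Put
$$\mu_g=g\,\phi(g^{-1}o)\qquad(g\in G).$$
Then $\mu_g$ is supported in $W=V\cap B_S(o)$, and for $s\in E$,
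$$\|s\mu_g-\mu_{sg}\|_1=\|\phi(g^{-1}o)-\phi(g^{-1}s^{-1}o)\|_1\leq\varepsilon/2.$$
Extend $g\mapsto\mu_g$ to a weak-$*$ continuous map $\xi\mapsto\mu_\xi$ from $\beta G$ to the Radon probability measures on $\beta V$. Each $\mu_\xi$ is supported on the closure $\overline{W}$ of $W$. The norm is weak-$*$ lower semicontinuous, so $\|s\mu_\xi-\mu_{s\xi}\|\leq\varepsilon/2$ for all $\xi$ and all $s\in E$.

Since $W$ may be infinite, we must bring these measures back to $V$. Let $\Omega\subset\beta V$ be the open $G$-invariant set of ultrafilters which contain a bounded set. For $\eta\in\Omega$, define
$$F_\eta(x)=\lim_{v\rightarrow\eta}d(x,v)^2\qquad(x\in X).$$
This function is continuous. By the CAT(0) inequality, if $m$ is the midpoint of $[x,x']$, then
$$F_\eta(m)\leq\tfrac12F_\eta(x)+\tfrac12F_\eta(x')-\tfrac14d(x,x')^2.$$
As $X$ is complete, $F_\eta$ has a unique minimum point $c(\eta)$, to which every minimizing sequence converges. The map $c:\Omega\longrightarrow X$ is $G$-equivariant.

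For fixed $x$, the function $\eta\mapsto F_\eta(x)$ is continuous on $\Omega$. Choose a dense sequence in $X$, and let $c_n(\eta)$ be its first term at which $F_\eta<\inf F_\eta+1/n$. On the closure of any bounded subset of $V$, the maps $c_n$ are Baire measurable, and hence so is their pointwise limit $c$.

Let $\lambda:X\longrightarrow\Prob(V)$ be the equivariant map given by the barycentric coordinates, and set
$$\zeta(\xi)=\int_{\overline{W}}\lambda(c(\eta))\,d\mu_\xi(\eta)\in\Prob(V).$$
Each coordinate of $\zeta$ is the integral of a bounded Baire function against a weak-$*$ continuous family of measures, so $\zeta$ is Borel. By the equivariance of $\lambda\circ c$,
$$\|s\zeta(\xi)-\zeta(s\xi)\|_1\leq\|s\mu_\xi-\mu_{s\xi}\|<\varepsilon$$
for all $s\in E$ and $\xi\in\beta G$, as required.
\end{proof}

\begin{Corollary}
A group acting properly and cocompactly by cellular isometries on a piecewise Euclidean CAT(0) complex of dimension at most $2$ is exact. In particular, it coarsely embeds into Hilbert space.
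\end{Corollary}

\begin{proof}
The complex is countable and has finitely many shapes, and the vertex stabilizers are finite.
\end{proof}

Recall that a finitely generated Artin group with labels $m_{st}\in\{2,3,\dots,\infty\}$ has \emph{dimension at most two} if $1/m_{st}+1/m_{tu}+1/m_{us}\leq1$ for all distinct standard generators $s,t,u$.

\begin{Corollary}
Every Artin group of dimension at most two is exact.
\end{Corollary}

\begin{proof}
The group acts with finitely many orbits of simplices on its modified Deligne complex, which has dimension at most $2$. Charney and Davis showed that this complex is CAT(0) for the piecewise Euclidean Moussong metric \cite{CD}. The vertex stabilizers are trivial, infinite cyclic, or dihedral Artin groups. The last are central extensions of virtually free groups by $\mathbb{Z}$, and so are exact. Theorem \ref{Groups} applies.
\end{proof}

We finally return to box spaces.

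\begin{Corollary}
No box space of a non-amenable group coarsely embeds into $X$. The same holds for any coarse disjoint union of finite connected graphs of bounded degree, with minimum degree at least $3$ and girth tending to infinity.
\end{Corollary}

\begin{proof}
Property A passes to spaces which coarsely embed into $X$. The spaces in the statement do not have property A, by \cite{Roe} and \cite{Wil} respectively.
\end{proof}

Thus the box spaces of non-abelian free groups in \cite{AGS} and \cite{Khu} embed coarsely into Hilbert space, but into no two-dimensional CAT(0) complex with finitely many shapes.

They do embed if infinitely many shapes are allowed, by the following well-known construction (compare \cite{Kon}). Given a finite connected graph of girth $g\geq3$, cone off each edge by an isosceles triangle with two sides of length $g$ and apex angle $2\pi/g$. The resulting complex is CAT(0). Two vertices at distance $\ell$ in the graph are at distance between $\min\{4\ell,2g\}$ and $2\pi\ell$ in it. Given a sequence of such graphs with girth tending to infinity, attach their cones by the apexes at widely spaced points of a ray. We obtain a two-dimensional CAT(0) complex into which the coarse disjoint union of the graphs coarsely embeds. So the hypothesis on shapes in the main theorem is necessary.

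\end{document}
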